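# Tight closure and plus closure for cones over abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that tight closure equals plus closure for all ideals and all finitely generated modules over the cone on a polarized abelian variety of any dimension, over an algebraically closed field of positive characteristic. The equality fails after adjoining one power series variable. In every prime characteristic we obtain a hypersurface of finite type over $\mathbb F_p$ in which tight closure is not plus closure, and another in which tight closure does not commute with inverting a single element. This answers two questions of Brenner and Monsky.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^e$. Let $M$ be a finitely generated module over a Noetherian domain $S$ of characteristic $p$. Write $F^e(M)$ for its base change along the $e$-th Frobenius, and $u^q\in F^e(M)$ for the image of $u\in M$. Then $u$ lies in

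- the *tight closure* $0^*_M$ if some $0\ne c\in S$ satisfies $cu^q=0$ for all $q\gg0$;
- the *plus closure* $0^+_M$ if $u\otimes1=0$ in $M\otimes_SS'$ for some module-finite extension domain $S'$;
- the *Frobenius closure* $0^F_M$ if $u^q=0$ for some $q$.

The closures of a submodule or ideal are defined by passing to the quotient. For an ample line bundle $L$ on a projective variety $X$, put $R(X,L)=\bigoplus_{n\ge0}H^0(X,L^n)$. We write $\mathfrak m$ for its homogeneous maximal ideal, and a hat denotes $\mathfrak m$-adic completion.

### Previous results

Smith [Sm] proved $I^*=I^+$ for parameter ideals in excellent local domains. Brenner proved it for homogeneous $\mathfrak m$-primary ideals in a normal homogeneous coordinate ring of an elliptic curve [Br1, Theorem 4.3]. He later proved it for homogeneous ideals in two-dimensional graded domains over $\overline{\mathbb F}_p$ [Br2].

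Dietz [Di, Corollary 4.2] extended both of Brenner's results, for standard graded rings, to all finitely generated modules killed by a power of $\mathfrak m$. He also described an obstruction to extending his method to arbitrary modules. For abelian varieties of higher dimension, Stäbler [St] obtained inclusion bounds for the related dagger closure.

Brenner and Monsky [BM] showed in characteristic $2$ that tight closure need not commute with localization. They deduced that $I^*\ne I^+$ can occur over $\overline{\mathbb F}_2(t)$. A second example in characteristic $2$ is in [B+]. The introduction of [BM] leaves two questions open:

1. Does $I^*=I^+$ hold in all domains of finite type over a finite field?
2. Does tight closure commute with localization at a single element? (See also [Ep].)

### New results

**Theorem A.** *Let $A$ be an abelian variety of dimension $g\ge1$ over $k$, and let $L$ be an ample line bundle on $A$. Put $R=R(A,L)$ and $B_e=R(A,[p^e]^*L)$, a module-finite extension of $R$ via $[p^e]^*$. Let $S$ be $R$, a localization of $R$, or $\widehat R$. Then every finitely generated $S$-module $M$ satisfies*
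$$0^*_M=0^+_M=\ker(M\to M\otimes_RB_e)\qquad\text{for all }e\gg0.$$
*In particular, $I^*=I^+$ for every ideal $I$ of $S$.*

The main theorem of [Br1] is the case where $g=1$, $S=R$ is standard graded, and $I$ is homogeneous and $\mathfrak m$-primary. To my knowledge, Theorem A is new for arbitrary ideals when $g=1$, and new even for homogeneous $\mathfrak m$-primary ideals when $g\ge2$.

**Corollary B.**

1. *If $A$ has $p$-rank zero, then $0^*_M=0^F_M$ in Theorem A.*
2. *Suppose that a projective variety $X$ admits a finite surjection from $A$, as do Kummer varieties and bielliptic surfaces. Then $0^*_M=0^+_M$ for every finitely generated module over any section ring or homogeneous coordinate ring of $X$.*
3. *The equality $0^*_M=0^+_M$ also holds for every finitely generated module over a normal two-dimensional standard graded domain over $\overline{\mathbb F}_p$.*

The next theorem shows that Theorem A does not survive adjoining a variable, and it answers both questions above negatively.

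**Theorem C.** *Let $K$ be any field of characteristic $p$, for example $\mathbb F_p$. Let $R=K[x,y,z]/(f)$, where*
$$f=x^3+y^3+z^3\quad(p\ne3),\qquad f=z^3+(y+z)x^2+xy^2\quad(p=3).$$

*(a) In $R[t]$, the ideal $I=(x^2,\,y^2,\,z^2+txy)$ satisfies $xyz\in I^*$ and $xyz\notin I^+$.*

*(b) In $R[s,t]$, the homogeneous ideal $J=(x^2,\,y^2,\,sz^2+txy)$ satisfies $xyz\in(J_s)^*$ and $xyz\notin(J^*)_s$.*

*Both statements also hold in the completions at the origin.*

*(c) Let $X$ be any smooth projective variety over $k$ with $\dim\operatorname{Pic}^0X>0$, and let $L$ be ample. Then $\widehat{R(X,L)}[[\tau]]$ has a two-generated ideal whose tight closure and plus closure differ.*

### Sources of the ideas

Section 3 adapts Mukai's computation of the Fourier transform of an ample bundle [Mk2] and Hacon's use of it in generic vanishing [Ha]. Multiplication maps on abelian cones appear in [Br1], [RSS] and [St]. The passage from graded to ungraded modules of finite length is Dietz's argument. Annihilating Tor by the Noether different is classical; compare [Wa].

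The ideal in Theorem C(a) deforms Singh's example $xyz\in(x^2,y^2,z^2)^*$ [Si]. Non-torsion line bundles with torsion specializations were recently used by Bhatt and Ma [BhM] for a different problem.

## 2. Quoted facts

We use the following facts about finitely generated modules over Noetherian domains.

**(T1)** One has $0^F_M\subseteq0^+_M\subseteq0^*_M$, and $0^*_M=0$ over a regular ring. Membership in each closure is preserved by module maps and by base change along inclusions of domains. See [HH2], [Sm].

**(T2)** Suppose $S$ is $F$-finite, $x\ne0$, and $S_x$ is regular. Then some power $c$ of $x$ is a *test element*: $cu^q=0$ for all $M$, all $u\in0^*_M$ and all $q$ [HH1, Theorem 3.4].

If $X$ is smooth and $R=R(X,L)$, then $\operatorname{Spec}R\setminus\{\mathfrak m\}$ is the smooth $\mathbb G_m$-bundle $\operatorname{Spec}_X\bigoplus_{n\in\mathbb Z}L^n$. So (T2) applies to every nonzero $x\in\mathfrak m$, in $R$, in its localizations, and (by excellence) in $\widehat R$.

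Now let $A$ be an abelian variety of dimension $g$. For (A1) and (A2), see [Mu].

**(A1)** The canonical bundle is trivial, and $[n]$ is finite flat of degree $n^{2g}$. If $N$ is ample, then $H^i(N)=0$ for $i>0$ and $H^i(N^{-1})=0$ for $i<g$.

**(A2)** Let $m:A\times A\to A$ be addition. The bundle $\Lambda=m^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}$ is trivial on $A\times0$ and on $0\times A$. Its restriction to any fibre of either projection lies in $\operatorname{Pic}^0A$. By the seesaw theorem, $([n]\times1)^*\Lambda\cong\Lambda^n$.

**(A3)** A vector bundle isomorphic to all its translates has a filtration with quotients in $\operatorname{Pic}^0A$ (Miyanishi and Mukai; [Mk1, Theorem 4.17]).

## 3. Killing almost zero cohomology classes

In this section $A$ and $L$ are as in Theorem A, and $F$ is the absolute Frobenius.

**Lemma 3.1.** *Let $H,N$ be line bundles on $A$, and let $x_0,\dots,x_g\in H^0(H)$ have no common zero. If $N\otimes H^{-j}$ is ample for $1\le j\le g+1$, then $H^0(N)=\sum_\nu x_\nu H^0(N\otimes H^{-1})$.*

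*Proof.* The Koszul complex resolves $N$ by sums of the bundles $N\otimes H^{-j}$, which have no higher cohomology. Hence the kernel of $(N\otimes H^{-1})^{\oplus(g+1)}\to N$ has vanishing $H^1$. ∎

Let $\mathcal V$ be a vector bundle on $A$. Call $c\in H^i(A,\mathcal V)$ *almost zero* if there are a line bundle $H$ and sections $x_0,\dots,x_g\in H^0(H)$ without common zero such that
$$x_\nu\cdot F^{e*}c=0\quad\text{in }H^i(A,F^{e*}\mathcal V\otimes H)\qquad\text{for all }\nu\text{ and }e.$$
Frobenius commutes with all morphisms, so if $c$ is almost zero, then so is $[n]^*c$.

**Theorem 3.2.** *If $c\in H^i(A,\mathcal V)$ is almost zero, then $[p^e]^*c=0$ for $e\gg0$.*

*Proof.* **Step 1. Every section of an ample line bundle $N$ annihilates every almost zero class.**

The Frobenius trace $F^e_*\omega_A\to\omega_A$ is a surjection of vector bundles compatible with automorphisms of $A$. Its kernel $\mathcal K$ is therefore translation invariant, so $H^1(\mathcal K\otimes N)=0$ by (A3) and (A1). Trivializing $\omega_A$ and tensoring with $N$, we get a map $F^e_*(N^q)\to N$ that is surjective on global sections. Thus any section $\sigma$ of $N$ factors as
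$$\mathcal O_A\xrightarrow{\ \sigma'\ }F^e_*(N^q)\longrightarrow N$$
for some $\sigma'\in H^0(N^q)$.

After tensoring with $\mathcal V$, the first arrow sends $c$ to $\sigma'\cdot F^{e*}c$. For $e\gg0$, Lemma 3.1 gives $\sigma'\in\sum_\nu x_\nu H^0(N^q\otimes H^{-1})$. Hence $\sigma'\cdot F^{e*}c=0$, and so $\sigma c=0$.

**Step 2. A family of maps that annihilate $c$.**

For $n\ge1$ put $\mathcal E_n=p_{1*}(\Lambda\otimes p_2^*L^n)$. The bundle $\Lambda\otimes p_2^*L^n$ is ample on the fibres of $p_1$. So its higher direct images vanish, and $\mathcal E_n$ is a vector bundle. Fix trivializations of $\Lambda|_{A\times0}$ and of the fibre of $L$ at $0$. Restriction to $A\times0$ then gives a map $\varepsilon_n:\mathcal E_n\to\mathcal O_A$.

By flat base change and (A2),
$$[n]^*\mathcal E_n\cong p_{1*}(\Lambda^n\otimes p_2^*L^n)=p_{1*}(m^*L^n\otimes p_1^*L^{-n})\cong H^0(L^n)\otimes_kL^{-n}.$$
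The last isomorphism holds because $(p_1,m)$ is an automorphism of $A\times A$.

Thus $[n]^*\varepsilon_n^\vee$ is a tuple of sections of $L^n$. By Step 1 it annihilates $[n]^*c$. If $p\nmid n$, the trace splits $\mathcal O_A\to[n]_*\mathcal O_A$, so $[n]^*$ is injective on the cohomology of vector bundles. Therefore
$$\varepsilon_n^\vee c=0\quad\text{in }H^i(\mathcal V\otimes\mathcal E_n^\vee)\qquad\text{whenever }p\nmid n.\tag{1}$$

**Step 3. Passage to an infinitesimal neighbourhood of $0$.**

Put $j=g-i$. For a map of vector bundles $\phi:\mathcal E\to\mathcal O_A$, let $W(\phi)$ be the image of $H^j(\mathcal V^\vee\otimes\mathcal E)\to H^j(\mathcal V^\vee)$. Serre duality gives
$$\phi^\vee c=0\iff c\text{ is orthogonal to }W(\phi).\tag{2}$$

Put $\mathcal G=p_1^*\mathcal V^\vee\otimes\Lambda$ and $\mathcal H=R^jp_{2*}\mathcal G$. Restriction to the fibre $A\times0$ defines a map from the stalk $\mathcal H_0$ to $H^j(\mathcal V^\vee)$. Let $W$ be its image.

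For $n\gg0$, Serre vanishing and the Leray spectral sequences of the two projections give
$$H^j(A,\mathcal V^\vee\otimes\mathcal E_n)=H^j(A\times A,\mathcal G\otimes p_2^*L^n)=H^0(A,\mathcal H\otimes L^n).$$
These identifications are compatible with restriction to $A\times0$. Since $\mathcal H\otimes L^n$ is globally generated for $n\gg0$, we get $W(\varepsilon_n)=W$ for such $n$. By (1) and (2), $c$ is orthogonal to $W$.

Let $Z_r\subset A$ be defined by the $r$-th power of the ideal of $0$, and put $\mathcal U_r=p_{1*}(\Lambda|_{A\times Z_r})$. This is a vector bundle with a surjective restriction map $\rho_r:\mathcal U_r\to\mathcal O_A$. By the theorem on formal functions,
$$\widehat{\mathcal H_0}=\varprojlim_rH^j(A\times Z_r,\mathcal G)=\varprojlim_rH^j(A,\mathcal V^\vee\otimes\mathcal U_r).$$
The terms are finite dimensional, so the system satisfies the Mittag-Leffler condition. The image of the limit in the term $r=1$ is therefore the stable image. This says that $W=W(\rho_r)$ for $r\gg0$. Fix such an $r$. By (2), $\rho_r^\vee c=0$.

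**Step 4. Trivializing $\mathcal U_r$.**

The bundle $\Lambda|_{A\times Z_r}$ is trivial on $A\times0$. So it has transition functions of the form $1+h$ with $h^r=0$, and its $q$-th power is trivial for $q\ge r$. By (A2),
$$[q]^*\mathcal U_r\cong p_{1*}(\Lambda^q|_{A\times Z_r})$$
is then a trivial bundle. Hence $[q]^*\rho_r^\vee$ is a nonzero map from $\mathcal O_A$ to a trivial bundle, and so it is a split injection. It annihilates $[q]^*c$, which forces $[q]^*c=0$. ∎

## 4. A separation result

The following substitute for the Artin–Rees lemma will remove the finite length hypothesis. The module $B$ need not be finitely generated.

**Proposition 4.1.** *Let $X$ be a smooth projective variety of dimension $g\ge1$ over $k$, and let $R=R(X,L)$. Let $B$ be an $\mathbb N$-graded $R$-module whose Koszul homology $H_1(x_0,\dots,x_g;B)$ vanishes for every homogeneous system of parameters. Let $M$ be a finitely generated module over a Noetherian $R$-algebra. Then for some $n$ the map*
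$$M\otimes_RB\longrightarrow(M/\mathfrak m^nM)\otimes_RB$$
*is injective on the submodule of elements killed by a power of $\mathfrak m$.*

*Proof.* Let $\mathfrak a\subseteq R$ be the ideal of elements that annihilate $\operatorname{Tor}_1^R(N,B)$ for all $R$-modules $N$. We first show that $\mathfrak a$ contains a power of $\mathfrak m$.

Let $\mathfrak n\ne\mathfrak m$ be a maximal ideal of $R$, lying over $\xi\in X$. Choose $a$ prime to $p$ with $L^a$ very ample. General elements $x_0,\dots,x_g\in R_a$ have the following properties:

- they have no common zero on $X$;
- $x_0(\xi)\ne0$;
- the differentials $d(x_\nu/x_0)$ span the cotangent space at $\xi$.

Then $R$ is finite over the polynomial ring $P=k[x_0,\dots,x_g]$. In a local fibre coordinate $w$ on the $\mathbb G_m$-bundle, $x_0$ is $w^a$ times a unit from the base. As $p\nmid a$, it follows that $(\Omega_{R/P})_{\mathfrak n}=0$.

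Let $\Delta$ be the kernel of the multiplication map $\mu:R\otimes_PR\to R$. Since $\Delta/\Delta^2=\Omega_{R/P}$, Nakayama's lemma shows that $\Delta$ vanishes after localizing at $\mu^{-1}(\mathfrak n)$. So there is $\theta\in R\otimes_PR$ with $\theta\Delta=0$ and $\mu(\theta)\notin\mathfrak n$. The map
$$B\to R\otimes_PB,\qquad b\mapsto\theta\cdot(1\otimes b)$$
is $R$-linear for the action on the left factor. Its composite with the multiplication map $R\otimes_PB\to B$ is multiplication by $\mu(\theta)$.

By hypothesis $\operatorname{Tor}_1^P(k,B)=0$, so $B$ is free over $P$ by the graded Nakayama lemma. Thus multiplication by $\mu(\theta)$ on $B$ factors through a free $R$-module, and $\mu(\theta)\in\mathfrak a$. Hence $\mathfrak a\not\subseteq\mathfrak n$ for every maximal ideal $\mathfrak n\ne\mathfrak m$. By the Nullstellensatz, $\mathfrak a\supseteq\mathfrak m^r$ for some $r\ge1$.

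Now let $y\in\mathfrak a$. Let $M'\subseteq M$ be the $y$-power torsion submodule, choose $b$ with $y^bM'=0$, and put $M''=M/M'$. For every $l$, the kernel of $y^l$ on $M''\otimes B$ is a quotient of $\operatorname{Tor}_1^R(M''/y^lM'',B)$. It is therefore killed by $y$. The exact sequence
$$M'\otimes B\to M\otimes B\to M''\otimes B\to0$$
now shows that $y^{b+1}$ kills all $y$-power torsion in $M\otimes B$.

If such a torsion element has the form $y^{b+1}v$, then $v$ is also $y$-power torsion, so $y^{b+1}v=0$. Thus the $y$-power torsion of $M\otimes B$ injects into $(M/y^{b+1}M)\otimes B$.

Apply this successively to generators $y_1,\dots,y_h$ of $\mathfrak m^r$, each time replacing $M$ by the quotient. The $\mathfrak m$-power torsion of $M\otimes B$ then injects into $(M/\mathfrak qM)\otimes B$, where $\mathfrak q$ is generated by powers of the $y_i$. Any $n$ with $\mathfrak m^n\subseteq\mathfrak q$ has the required property. ∎

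## 5. Proofs of Theorem A and Corollary B

Keep the notation of Theorem A. Put $B=\varinjlim B_e$, with transition maps $[p]^*$. This is an $\mathbb N$-graded $R$-algebra.

**Lemma 5.1.** *The module $B$ satisfies the hypothesis of Proposition 4.1.*

*Proof.* We have $H^0_{\mathfrak m}(B_e)=H^1_{\mathfrak m}(B_e)=0$. For $0<i<g$, (A1) gives
$$H^{i+1}_{\mathfrak m}(B_e)=\bigoplus_{n\in\mathbb Z}H^i(A,[p^e]^*L^n)=H^i(A,\mathcal O_A).$$
Every class in $H^i(A,\mathcal O_A)$ is almost zero, again by (A1). So Theorem 3.2 gives $H^j_{\mathfrak m}(B)=0$ for $j\le g$.

Let $P$ be the polynomial ring on a homogeneous system of parameters $x_0,\dots,x_g$. The spectral sequence $\operatorname{Ext}^a_P(k,H^b_{\mathfrak m}(B))\Rightarrow\operatorname{Ext}^{a+b}_P(k,B)$ gives $\operatorname{Ext}_P^g(k,B)=0$. By self-duality of the Koszul complex, this group is $H_1(x_0,\dots,x_g;B)$. ∎

**Lemma 5.2.** *Let $M$ be a finitely generated $R$-module killed by a power of $\mathfrak m$, and let $u\in0^*_M$. Then $u\otimes1=0$ in $M\otimes_RB$.*

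*Proof.* By (T2), we can choose $a$ and a system of parameters $x_0,\dots,x_g\in R_a$ consisting of test elements that kill $M$.

*The graded case.* Suppose $M$ is graded. The equations $x_\nu u^q=0$ then hold for each homogeneous component of $u$. So, after shifting, we may assume that $u$ is homogeneous of degree $0$.

Take a finite graded free presentation $G_1\to G_0\to M\to0$. Replacing each $R(n)$ by $L^n$ gives an exact sequence of vector bundles
$$0\to\mathcal V\to\mathcal G_1\to\mathcal G_0\to0,$$
where surjectivity holds because $M$ is supported at $\mathfrak m$. Lift $u$ to $\tilde u\in H^0(\mathcal G_0)$, and let $c\in H^1(\mathcal V)$ be the boundary of $\tilde u$.

The equation $x_\nu u^q=0$ says that $x_\nu F^{e*}\tilde u$ lifts to a section of $F^{e*}\mathcal G_1\otimes L^a$. Hence $c$ is almost zero. By Theorem 3.2, for large $e$ the section $[p^e]^*\tilde u$ lifts to $H^0([p^e]^*\mathcal G_1)=(G_1\otimes_R B_e)_0$. So $u\otimes1=0$ in $M\otimes_R B_e$.

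*The general case* (following [Di, Theorem 3.5]). Put $\overline B=B/(x_0,\dots,x_g)B$. Lemma 3.1, applied to $H=[p^e]^*L^a$ and $N=[p^e]^*L^n$, shows that $\overline B_n=0$ for $n>(g+1)a$. Therefore $Q=\operatorname{Hom}_k(\overline B,k)$ is a graded $R$-module. It is killed by a power of $\mathfrak m$.

Suppose $u\otimes1\ne0$ in $M\otimes_R B=M\otimes_R\overline B$. Choose a $k$-linear functional taking the value $1$ on this element. By adjunction it gives an $R$-linear map $\phi:M\to Q$ with $\phi(u)(1)=1$.

The image of $\phi$ lies in a finitely generated graded submodule $M'\subseteq Q$, and $\phi(u)\in0^*_{M'}$. By the graded case, $\phi(u)\otimes1=0$ in $M'\otimes_R B$. But evaluation $M'\otimes_RB\to k$ sends this element to $1$, a contradiction. ∎

**Proof of Theorem A.** The ring $S\otimes_RB_e$ is a module-finite extension domain of $S$. (For $S=\widehat R$, it is the completion $\prod_n(B_e)_n$ of a graded domain.) Hence
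$$\ker(M\to M\otimes_RB_e)\subseteq0^+_M\subseteq0^*_M.$$
These kernels increase with $e$, so they stabilize at $\ker(M\to M\otimes_RB)$. It remains to show that each $u\in0^*_M$ vanishes in $M\otimes_RB$.

For every nonzero $x\in\mathfrak m$, the ring $S_x$ is regular, so $u$ vanishes in $M_x$. Thus $u$ is killed by a power of $\mathfrak m$. By Lemma 5.1 and Proposition 4.1, it suffices to show for every $n$ that the image $\bar u\in\overline M=M/\mathfrak m^nM$ vanishes in $\overline M\otimes_RB$.

The module $\overline M$ has finite length over $R$, and its Frobenius base changes over $R$ and over $S$ agree. By (T2), some nonzero element of $R$ is a test element for $S$. Hence $\bar u\in0^*_{\overline M}$ also over $R$, and Lemma 5.2 finishes the proof. ∎

**Proof of Corollary B.** (1) If $A$ has $p$-rank zero, then $[p^e]$ is purely inseparable. Since $R$ is normal, $B_e\subseteq R^{1/q'}$ for some power $q'$ of $p$. Now apply Theorem A.

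(2) Let $R'$ be the ring in question, and let $L$ be the pullback to $A$ of the corresponding ample line bundle. Then $R=R(A,L)$ is a module-finite extension of $R'$. If $u\in0^*_M$, then $u\otimes1\in0^*_{M\otimes_{R'}R}$. So $u$ vanishes in $M\otimes_{R'}B_e$ for some $e$.

(3) Such a ring $R$ is a section ring of a smooth curve. Let $B=R^{+\mathrm{gr}}$ be its $\mathbb N$-graded absolute integral closure. Every homogeneous system of parameters is a regular sequence on $B$ [HH3, Theorem 5.15], so Proposition 4.1 applies. The statement of Lemma 5.2 for this $R$ and $B$ is [Di, Corollary 4.2], which rests on [Br2]. The last two paragraphs of the proof of Theorem A now apply unchanged. ∎

## 6. Proof of Theorem C

### 6.1. A class that survives all finite extensions

Let $X$ be a smooth projective variety of positive dimension over $k$. Put
$$R=R(X,L),\qquad D=k[[\tau]],\qquad T=\widehat R[[\tau]].$$
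The ring $T$ is a normal domain, and it is the $\mathfrak m$-adic completion of $R\otimes_kD$. For a module-finite extension domain $T'$ of $T$, put $U'=\operatorname{Spec}T'\setminus V(\mathfrak m)$. There is a natural map $\pi':U'\to X_D$, and $\pi'^*L$ is canonically trivial. When $T'=T$, we write $\pi:U\to X_D$.

**Lemma 6.1.** *Let $\mathcal N$ be a line bundle on $X_D$ that is trivial on the special fibre and nontrivial on the generic fibre. Let $\gamma\in H^1(X_D,\mathcal N)$ be the boundary of $1$ under*
$$0\to\mathcal N\xrightarrow{\ \tau\ }\mathcal N\to\mathcal O_X\to0.$$
*Then $\pi'^*\gamma\ne0$ for every $T'$.*

*Proof.* First, the generic fibre $\mathcal N_\eta$ is not torsion. Indeed, $\mathcal N$ defines a map from $\operatorname{Spec}D$ to the abelian variety $(\operatorname{Pic}^0X)_{\rm red}$, sending the closed point to $0$. If $\mathcal N_\eta$ were torsion, this map would factor through a finite $k$-scheme. It would then be constant, and $\mathcal N_\eta$ would be trivial.

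Suppose $\pi'^*\gamma=0$. The displayed sequence remains exact on $U'$, since $\tau$ is a nonzerodivisor there. So $1$ lifts to a section $\sigma$ of $\pi'^*\mathcal N$.

Let $n$ be the degree of the extension of fraction fields of $T\subseteq T'$. Since $U$ is normal, the field norm gives a section $\operatorname{Nm}(\sigma)\in H^0(U,\pi^*\mathcal N^n)$. This section also lifts $1$. To see this, work near a point where $\tau=0$ and choose a generator $\epsilon$ of $\pi^*\mathcal N$ lifting $1$. Then $\sigma=(1+\tau b)\epsilon$ with $b$ integral over $\mathcal O_U$, and $\operatorname{Nm}(1+\tau b)\equiv1\pmod\tau$.

By flat base change,
$$H^0(U,\pi^*\mathcal N^n)=T\otimes_{R\otimes_kD}\bigoplus_{j\in\mathbb Z}H^0(X_D,\mathcal N^n\otimes L^j).$$
The summands with $j\le0$ vanish, because $\mathcal N_\eta^n$ is numerically trivial but not trivial. Consequently, restriction to $\tau=0$ maps this module into
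$$\mathfrak m\widehat R\subsetneq\widehat R=H^0(\operatorname{Spec}\widehat R\setminus\{\mathfrak m\},\mathcal O).$$
So $1$ does not lift, a contradiction. ∎

### 6.2. Proof of (a)

We will prove that $x(xyz)^q\in I^{[q]}$ for all $q$, and that $xyz$ is not in the plus closure of $I$ in the completion. Both assertions descend from $\overline K$ to $K$, and together they give (a) in $R[t]$ and in its completion. So assume $K=k$.

Write $f=z^3+\ell_1x^2+\ell_2y^2$, where $(\ell_1,\ell_2)=(x,y)$ if $p\ne3$ and $(\ell_1,\ell_2)=(y+z,x)$ if $p=3$. In both cases $\ell_1,\ell_2,z$ are linearly independent, and $C=\operatorname{Proj}R$ is a smooth cubic. (For $p=3$, the equations $f_z=f_x=f=0$ force $x=0$, $y=0$ and $z=0$ in turn.)

On $C\times\mathbb A^1$, define a rank two bundle $\mathcal S$ with trivial determinant by
$$0\to\mathcal S\to\mathcal O(1)^{\oplus3}\xrightarrow{(x^2,\ y^2,\ z^2+txy)}\mathcal O(3)\to0.\tag{3}$$

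Give $t$ degree $0$. The ring $k[t][x,y,z]/(x^2,y^2,z^2+txy)$ is free over $k[t]$ on the squarefree monomials in $x,y,z$. In this ring $f=-txyz$. Hence
$$H^1(C\times\mathbb A^1,\mathcal S)=(R[t]/I)_3\cong k[t]/(t),\tag{4}$$
and this module is generated by the boundary $\delta(xyz)$. Since $C$ is a curve, the formation of this $H^1$ commutes with base change.

*Every geometric fibre $\mathcal S_\alpha$ is semistable.* For $\alpha\ne0$, (4) and Riemann–Roch give $H^0(\mathcal S_\alpha)=0$. This excludes line subbundles of positive degree, since these have sections. For $\alpha=0$, the syzygy $(\ell_1,\ell_2,z)$ is a nowhere vanishing section, so $\mathcal S_0$ is an extension of $\mathcal O_C$ by $\mathcal O_C$.

By Atiyah [At], a semistable bundle of rank two and degree zero on an elliptic curve over an algebraically closed field is an extension of two line bundles of degree zero. This applies to every $\mathcal S_\alpha$.

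*Tight closure.* It follows that $H^1(C,(F^{e*}\mathcal S_\alpha)(1))=0$ for all $\alpha\in k$ and all $e$. This group is the fibre at $t=\alpha$ of the finitely generated $k[t]$-module $(R[t]/I^{[q]})_{3q+1}$. So that module is zero, and $x(xyz)^q\in I^{[q]}$.

*Plus closure.* Over some finite extension of $k((t))$, the bundle $\mathcal S$ has a line subbundle of degree zero. Let $D\cong k[[\tau]]$ be the valuation ring of this extension. Saturate the subbundle to a subsheaf $\mathcal N'\subset\mathcal S_D$.

The sheaf $\mathcal N'$ is reflexive of rank one on the regular surface $C_D$, hence invertible. Its special fibre has degree zero and maps nontrivially to $\mathcal S_0$. By semistability, this map vanishes nowhere. So $\mathcal N=\mathcal S_D/\mathcal N'$ is a line bundle of degree zero on the fibres.

The special fibre $\mathcal N_0$ is a quotient of an extension of $\mathcal O_C$ by $\mathcal O_C$. It therefore has a nonzero section and is trivial. The generic fibre $\mathcal N_\eta$ is nontrivial, because $H^1(\mathcal N_\eta)$ is a quotient of $H^1(\mathcal S_\eta)=0$. Thus Lemma 6.1 applies to $\mathcal N$.

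Suppose that $xyz$ lies in the plus closure of $I$ in $\widehat R[[t]]$. Then $xyz\in IT'$ for some module-finite extension domain $T'$ of $T=\widehat R[[\tau]]$. Pulling (3) back to $U'$ gives $\pi'^*\delta(xyz)=0$.

But $\delta(xyz)$ generates the $D$-module $H^1(C_D,\mathcal S_D)$, which surjects onto $H^1(C_D,\mathcal N)$. So $\pi'^*$ kills all of $H^1(C_D,\mathcal N)$. This contradicts Lemma 6.1. ∎

### 6.3. Proof of (b)

We have $R[s,t]_s=R[t/s][s^{\pm1}]$, and $J_s$ is the extension of the ideal $I$ formed with the variable $t/s$. So (a) gives $xyz\in(J_s)^*$. This containment persists if we complete at the origin before inverting $s$.

It remains to show that no element $s^nxyz$ lies in $J^*$. By (T1), we may assume $K=k$ and work in the completion $\widehat R[[s,t]]$.

Suppose that $s^nxyz$ lies in the tight closure of $J$ there. By (T2), some power $x^b$ is a test element of this ring. Homogeneous ideals of $R[s,t]$ are contracted from the completion, so in $R[s,t]$ we have
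$$x^bs^{nq}(xyz)^q\in(x^{2q},\ y^{2q},\ s^qz^{2q}+t^qx^qy^q)\qquad\text{for all }q.\tag{5}$$
The element and the three generators lie in $R[s^q,t^q]$, over which $R[s,t]$ is free. Hence (5) already holds in $R[s^q,t^q]$.

Let $M$ be the part of $R[s,t]/J$ of degree $n$ in $s,t$. It is a finitely generated $R$-module, with a presentation whose bases are given by monomials in $s,t$. Raising the entries of this presentation to the $q$-th power identifies $F^e(M)$ with the part of degree $nq$ in $s,t$ of
$$R[s^q,t^q]/(x^{2q},\ y^{2q},\ s^qz^{2q}+t^qx^qy^q).$$
Thus (5) says that $s^nxyz\in0^*_M$, with tight closure taken over $R$.

By Theorem A, $s^nxyz\in JB_e[s,t]$ for some $e$. Setting $s=1$ gives $xyz\in IB_e[t]$. Since $B_e[t]$ is a module-finite extension domain of $R[t]$, this contradicts (a). ∎

### 6.4. Proof of (c)

Use the notation of §6.1. A nonconstant formal arc through $0$ in $\operatorname{Pic}^0X$ gives a line bundle $\mathcal N$ and a class $\gamma$ as in Lemma 6.1. Choose $a$ such that $L^a$ is very ample and $H^1(X,L^a)=0$. By Nakayama's lemma,
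$$H^1(X_D,\mathcal N^j\otimes L^a)=0\qquad\text{for all }j\in\mathbb Z.\tag{6}$$
In particular, every section of $L^a$ on $X$ lifts to a section of $\mathcal N^j\otimes L^a$.

Take two sections of $L^a$ whose divisors have no common component, and lift them to sections $w_1,w_2$ of $\mathcal N^{-1}\otimes L^a$. Then $V(w_1,w_2)$ has codimension at least two in $X_D$. Choose a nonzero section $h$ of $\mathcal N\otimes L^a$, and put $f_i=hw_i\in R_{2a}\otimes_k D$. The sequence
$$0\to\mathcal N\xrightarrow{(-w_2,\,w_1)}(L^a)^{\oplus2}\xrightarrow{(f_1,\,f_2)}L^{3a}$$
is exact, and so are its Frobenius pullbacks.

Its pullback to $U'$ is also exact whenever $T'$ is normal. Indeed, $\pi$ is flat and $U'$ is finite over the normal scheme $U$, so $V(w_1,w_2)$ still has codimension at least two on $U'$.

By (6) with $j=0$, the class $\gamma$ is the boundary of a global section $u\in R_{3a}\otimes_k D$ of the image sheaf of $(f_1,f_2)$. By (6) with $j=q$, we have $R_au^q\subseteq(f_1^q,f_2^q)$ for all $q$. So $u\in((f_1,f_2)T)^*$.

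Suppose $u\in(f_1,f_2)T'$ for a module-finite extension domain $T'$. After normalizing $T'$, we get $\pi'^*\gamma=0$, which contradicts Lemma 6.1. Hence $u\notin((f_1,f_2)T)^+$. ∎
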